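# Invariant monotone couplings of determinantal measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two determinantal measures with kernels $Q_0\le Q_1$ on a countable set have a monotone coupling invariant under all common symmetries of the kernels. In particular, the wired and free uniform spanning forests of every connected locally finite graph have an automorphism-invariant monotone coupling. The best previous results assumed soficity. We also prove, for every countable group, the Fuglede–Kadison domination bound conjectured by Lyons, and show that it is optimal for all kernels exactly when the group is amenable. Finally, on every nonamenable group we exhibit an invariant process that dominates an i.i.d. process but does not dominate it invariantly.

## 1. Introduction

Let $E$ be a countable set, and let $(e_x)$ be the standard basis of $\ell^2(E)$. A *kernel* is an operator $0\le Q\le I$ on $\ell^2(E)$. The determinantal measure $\mathbf P^Q$ is the law of the random set $X\subseteq E$ with
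$$\mathbf P(F\subseteq X)=\det Q_F\qquad(F\text{ finite}),$$
where $Q_F$ is the compression of $Q$ to $\ell^2(F)$. A coupling $(X,Y)$ is *monotone* if $X\subseteq Y$ almost surely. We write $\mu\preceq\nu$ if the laws $\mu,\nu$ have a monotone coupling. The product measure with marginals $p=(p_x)$ is denoted $\mathrm{Ber}(p)$.

### Previous results

Lyons [L03] and Borcea, Brändén and Liggett [BBL] proved that $Q_0\le Q_1$ implies $\mathbf P^{Q_0}\preceq\mathbf P^{Q_1}$. The main example is the domination $\mathsf{WSF}\preceq\mathsf{FSF}$ between the wired and free uniform spanning forests [BLPS]. It is a long-standing question whether the coupling of these forests can be chosen invariant under the automorphisms of the graph; see [LP, Chapter 10], [M] and [LT].

For amenable groups one can average any monotone coupling [AL, Proposition 8.6]. Lyons and Schramm asked in 1997 whether domination between invariant processes on a Cayley graph always has an invariant witness. Mester [M] found a counterexample on the product of a tree and a cycle. The positive results beyond amenability are as follows.

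- Bowen [B] coupled the two forests invariantly on Cayley graphs of residually amenable groups.
- Lyons and Thom [LT] treated ordered equivariant kernels on the vertices or edges of Cayley graphs of sofic groups, and on sofic unimodular random networks.

The method of [LT] needs finite models of the graph. These do not exist for nonunimodular transitive graphs, nor for all unimodular random networks [BCLV]. It was recently shown that $\mathsf{FSF}$, and every invariant determinantal process on a countable group, is a factor of i.i.d. [O]. That property alone does not give an invariant monotone coupling, as Theorem C below shows.

A second problem concerns domination of product measures. Lyons and Steif [LS] proved that a stationary determinantal process on $\mathbb Z^d$ with symbol $f$ dominates $\mathrm{Ber}(p)$ if and only if $p\le\exp\int\log f$. Lyons [L14, §5] conjectured an extension to noncommutative groups, with the Fuglede–Kadison determinant in place of this geometric mean. Ray and Spinka [RS, §5.3] asked whether an invariant process can dominate i.i.d. processes of strictly higher density than it dominates invariantly.

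### New results

A *monomial unitary* is an operator $Ue_x=c_xe_{gx}$, where $g$ is a permutation of $E$ and $|c_x|=1$. It acts on subsets of $E$ through $g$, and $\mathbf P^{UQU^*}=g_*\mathbf P^Q$.

**Theorem A.** *Let $\Gamma$ be any group of monomial unitaries on $\ell^2(E)$, and let $Q_0\le Q_1$ be kernels commuting with $\Gamma$. Then $\mathbf P^{Q_0}$ and $\mathbf P^{Q_1}$ have a $\Gamma$-invariant monotone coupling.*

There is no hypothesis on the group or on its action.

**Corollary 1.** *On every connected locally finite network, $\mathsf{WSF}$ and $\mathsf{FSF}$ have a monotone coupling invariant under all automorphisms. On every unimodular random network they have a unimodular monotone coupling.*

**Corollary 2.** *Any two kernels $Q,Q'$ commuting with $\Gamma$ have an invariant coupling $(X,X')$ of their determinantal measures such that*
$$\mathbf P(x\in X\triangle X')\le |Q-Q'|(x,x)\qquad(x\in E).$$
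*Here $|\cdot|$ is the operator absolute value. In particular, on every countable group the $\bar d$-distance is at most the normalized trace norm $\|Q-Q'\|_1$.*

Put $(\log Q)(x,x)=\int\log t\,d\mu_x(t)\in[-\infty,0]$, where $\mu_x$ is the spectral measure of $Q$ at $e_x$.

**Theorem B.** *Let $Q$ be a kernel on $\ell^2(E)$.*

1. *For $p\in[0,1]^E$, we have $\mathrm{Ber}(p)\preceq\mathbf P^Q$ if and only if $\prod_{x\in F}p_x\le\det Q_F$ for every finite $F$.*
2. *For $p_x=\exp\big((\log Q)(x,x)\big)$, there is a monotone coupling of $\mathrm{Ber}(p)$ and $\mathbf P^Q$ invariant under all monomial unitaries commuting with $Q$.*

Now let a countable group $\Gamma$, with identity $o$, act on $E=\Gamma$ by left translation, and let $Q$ commute with this action. Its Fuglede–Kadison determinant is $\mathrm{FK}(Q)=\exp\big((\log Q)(o,o)\big)$. Let $p_{\rm dom}(Q)$ be the supremum of the constants $p$ with $\mathrm{Ber}(p)\preceq\mathbf P^Q$. Define $p_{\rm inv}(Q)$ in the same way, requiring an invariant coupling.

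**Theorem C.** *For every countable group and every equivariant kernel,*
$$\mathrm{FK}(Q)\le p_{\rm inv}(Q)\le p_{\rm dom}(Q)=\inf_{0<|F|<\infty}(\det Q_F)^{1/|F|}.$$
*If $\Gamma$ is amenable, these quantities are equal. If $\Gamma$ is nonamenable, there is a kernel in the real group ring with $p_{\rm inv}(Q)<p_{\rm dom}(Q)$.*

Applying Theorem B to both $Q$ and $I-Q$ gives Lyons's conjectured bounds
$$\mathrm{Ber}(\mathrm{FK}(Q))\preceq\mathbf P^Q\preceq\mathrm{Ber}(1-\mathrm{FK}(I-Q))$$
on every countable group, with invariant couplings. By Theorem C, they are optimal for all $Q$ exactly when $\Gamma$ is amenable. The example in Theorem C answers the question of Ray and Spinka on every nonamenable Cayley graph, including the regular trees of degree at least three.

The coupling in Theorem A is a weak limit. We do not claim that it is a factor of i.i.d.

### Method

We use prediction entropy as in Popescu's work on maximal entropy interpolation [P], and our proof of Theorem A resembles the lifting scheme of that work. There, entropy is the log-determinant of a prediction error, which is a Schur complement and needs no Fourier transform. A lifting is built by one-step extensions. The central choice at each step preserves a Schur complement and yields the unique solution of maximal entropy.

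Here we build a coupling by one-step extensions. Each step preserves the correction term in a Schur complement, which reduces it to finite problems. We solve these by their unique maximal entropy solutions, so symmetry is preserved. Prediction entropy then gives Theorems B and C. No theorem of [P] is needed as an input.

Related ideas appear in [RS], which uses invariant random sets to decouple a process, and in [A], which proves a Szegő theorem for random orders. Other classical devices are credited where they occur.

## 2. Tools

Write $Q_{BC}$ for the block of $Q$ with rows $B$ and columns $C$, and $I_C$ for the projection onto $\ell^2(C)$. We use the following standard facts [L14, §2].

**(D1)** For finite disjoint sets $C,F$ and $\xi\subseteq C$, inclusion–exclusion gives
$$\mathbf P^Q(X\cap C=\xi,\ F\subseteq X)=(-1)^{|C\setminus\xi|}\det\,(Q-I_{C\setminus\xi})_{C\cup F}.$$
The complement of $X$ has law $\mathbf P^{I-Q}$. Entrywise convergence of kernels implies weak convergence of the measures.

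**(D2)** If $K\le K'$ are kernels on a finite set, then $\mathbf P^K\preceq\mathbf P^{K'}$ [L03, BBL].

The space of laws on $2^E\times2^E$ is weakly compact. Invariance and monotonicity pass to weak limits.

We also use *gluing*. Two joint laws on standard Borel spaces with a common marginal can be combined by making the remaining coordinates conditionally independent given the common one. The result is uniquely determined by the two laws, so it is invariant if they are.

### Conditioning

The following formula is standard for finite $C$; compare [ST].

**Lemma 3.** *Let $\delta I\le Q\le(1-\delta)I$ with $\delta>0$, and let $\xi\subseteq C\subseteq E$. The operator $M=Q_C-I_{C\setminus\xi}$ on $\ell^2(C)$ has spectrum in $\Sigma_\delta=\{t\in\mathbb R:\delta\le|t|\le1\}$. For finite $B\subseteq E\setminus C$, the Schur complement*
$$K^Q_B(C,\xi)=Q_B-Q_{BC}M^{-1}Q_{CB}$$
*is a kernel and is a Borel function of $(Q,C,\xi)$. If $X\sim\mathbf P^Q$, the conditional law of $X\cap B$ given $X\cap C$ is determinantal with kernel $K_B^Q(C,X\cap C)$.*

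*Proof.* The operator $M$ is a self-adjoint contraction. Write $f\in\ell^2(C)$ as $f_1+f_0$, with supports in $\xi$ and $C\setminus\xi$ respectively. Then
$$\operatorname{Re}\langle Mf,f_1-f_0\rangle=\langle Qf_1,f_1\rangle+\langle(I-Q)f_0,f_0\rangle\ge\delta\|f\|^2.$$
Thus $\|Mf\|\ge\delta\|f\|$, which proves the spectral assertion.

Suppose $C$ is finite, and put $K=K^Q_B(C,\xi)$. By (D1) and Schur's determinant formula,
$$\mathbf P(F\subseteq X\mid X\cap C=\xi)=\det K_F\qquad(F\subseteq B).$$
By inclusion–exclusion, the principal minors of $I-K$ are probabilities too. Since $K$ is Hermitian, $0\le K\le I$.

For general $C$, take finite sets $E_n\uparrow E$ and put $C_n=C\cap E_n$. The operators $M_n=I_{C_n}MI_{C_n}+I_{C\setminus C_n}$ converge strongly to $M$, and $\|M_n^{-1}\|\le1/\delta$. Hence
$$M_n^{-1}-M^{-1}=M_n^{-1}(M-M_n)M^{-1}\to0$$
strongly. It follows that $K_B^Q(C_n,\xi\cap C_n)\to K_B^Q(C,\xi)$. The limit is therefore a kernel and is Borel. Martingale convergence identifies the conditional law. ∎

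Suppose $Q$ and $Q+D$ both satisfy the hypothesis, and $D$ vanishes on all rows and columns indexed by $C$. Then the correction term is the same for both, so
$$K_B^{Q+D}(C,\xi)=K_B^Q(C,\xi)+D_B.\tag{1}$$

The next lemma uses polynomial approximation of an inverse, as in the work of Demko, Moss and Smith on band matrices.

**Lemma 4.** *Given $\delta,\varepsilon>0$ and an integer $\beta$, there is an integer $R\ge1$ with the following property. Let $\rho$ be a graph distance on $E$, possibly taking the value $\infty$. Suppose that $\delta I\le Q\le(1-\delta)I$ and that $Q(x,y)=0$ whenever $\rho(x,y)>2$. Let $|B|\le\beta$, and let $(C,\xi)$ and $(C',\xi')$ be conditionings disjoint from $B$ that agree within distance $R$ of $B$. Then the determinantal measures with kernels $K_B^Q(C,\xi)$ and $K_B^Q(C',\xi')$ are within $\varepsilon$ in total variation.*

*Proof.* By uniform continuity, there is $\gamma>0$ such that kernels of size at most $\beta$ at norm distance at most $2\gamma$ give measures within $\varepsilon$. Choose a polynomial $q$, of degree $m$, with $|q(t)-1/t|\le\gamma$ on $\Sigma_\delta$.

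By Lemma 3, $K_B^Q(C,\xi)$ is within $\gamma$ of $Q_B-Q_{BC}\,q(M)\,Q_{CB}$. Expanding the matrix products shows that this last matrix involves only sites within distance $2m+2$ of $B$. With $R=2m+2$, it is the same for both conditionings. ∎

### Sequential replacement

The next construction is a version of the Rosenblatt transform. It works for any total order, because the original configuration is sampled first and no recursion is needed.

Let $(B_i)_{i\in S}$ be disjoint finite subsets of $E$, indexed by a countable set with a total order $\prec$. Put
$$C=E\setminus\bigcup_iB_i,\qquad C_i=C\cup\bigcup_{j\prec i}B_j.$$
For a random set $X$, let $\nu_i$ be the conditional law of $X\cap B_i$ given $X\cap C_i$. Let $\pi_i$ be a law on $2^{B_i}$ that is a measurable function of $X\cap C$ alone.

Given $X$, define $Z$ as follows. Set $Z\cap C=X\cap C$. Independently for each $i$, keep the configuration $\omega=X\cap B_i$ with probability $\min\{1,\pi_i(\omega)/\nu_i(\omega)\}$. Otherwise replace it by a sample from the normalization of $(\pi_i-\nu_i)_+$.

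**Lemma 5.** *Given $X\cap C$, the sets $Z\cap B_i$ are independent with laws $\pi_i$. Moreover,*
$$\mathbf P(Z\cap B_i\ne X\cap B_i)=\mathbf E\|\nu_i-\pi_i\|_{\rm TV}.$$
*If every block is a single site whose occupation probability under $\pi_i$ is almost surely at most that under $\nu_i$, then $Z\subseteq X$.*

*Proof.* Realize the choices by independent uniform variables $w_i$, independent of $X$. Let $\mathcal F_i$ be generated by $X\cap C_i$ and $(w_j)_{j\prec i}$. Then $X\cap C$ and all $Z\cap B_j$ with $j\prec i$ are $\mathcal F_i$-measurable.

Given $\mathcal F_i$, the set $X\cap B_i$ still has law $\nu_i$, and our rule is the usual maximal coupling of $\nu_i$ and $\pi_i$. So $Z\cap B_i$ has conditional law $\pi_i$, and the disagreement formula holds. To obtain independence for $i_1\prec\dots\prec i_k$, condition successively on $\mathcal F_{i_k},\dots,\mathcal F_{i_1}$.

Under the last hypothesis, a vacant site is kept with probability one. ∎

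### The central coupling

For laws $\pi\preceq\pi'$ on the subsets of a finite set, the monotone couplings form a nonempty compact convex set. Let $\kappa(\pi,\pi')$ be its element of maximal Shannon entropy. It is unique by strict concavity, so $\kappa$ commutes with bijections of the underlying set.

The maximal entropy is an upper semicontinuous function of $(\pi,\pi')$, by compactness. Hence $\kappa$ has a Borel graph and is a Borel map.

## 3. Proof of Theorem A

Let $\mathcal A$ be the unital $*$-algebra of bounded operators that commute with $\Gamma$ and have a bounded number of nonzero entries in each row and column. We first approximate within $\mathcal A$, following the proof of Kaplansky's density theorem.

**Lemma 6.** *There are $A_n,V_n\in\mathcal A$ and $\delta_n>0$ such that*
$$\delta_nI\le A_n\le A_n+V_nV_n^*\le(1-\delta_n)I,$$
*and such that $A_n\to Q_0$ and $A_n+V_nV_n^*\to Q_1$ strongly.*

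*Proof.* Let $T$ be a kernel commuting with $\Gamma$. Obtain $T_n$ by replacing all entries of modulus less than $1/n$ by zero. At most $n^2$ entries survive in each row or column, so $T_n$ is self-adjoint with norm at most $n^2$. Conjugation by a monomial unitary only permutes entries and changes their phases. Thus $T_n\in\mathcal A$.

For finitely supported $f$ we have $T_nf\to Tf$, and therefore
$$\big((T_n\pm i)^{-1}-(T\pm i)^{-1}\big)(T\pm i)f=(T_n\pm i)^{-1}(T-T_n)f\to0.$$
The vectors $(T\pm i)f$ are dense and the resolvents are contractions, so the resolvents converge strongly. By Stone–Weierstrass, $\varphi(T_n)\to\varphi(T)$ strongly for every $\varphi\in C_0(\mathbb R)$.

Fix such a $\varphi$ with values in $[0,1]$ and with $\varphi(t)=t$ on $[0,1]$. Choose polynomials $\varphi_n$ with $0\le\varphi_n\le1$ and $|\varphi_n-\varphi|\le1/n$ on $[-n^2,n^2]$. Then the kernels $\varphi_n(T_n)\in\mathcal A$ converge strongly to $T$.

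Apply this to obtain kernels $a_n\to Q_0^{1/2}$ and $b_n\to(Q_1-Q_0)^{1/2}$ in $\mathcal A$. Put $s_n=a_n^2+b_n^2$, so that $0\le s_n\le2I$ and $s_n\to Q_1$ strongly. Let $\psi(t)=\max(1,t)^{-1/2}$. Choose polynomials $\psi_n$ converging uniformly to $\psi$ on $[0,2]$, with $0\le\psi_n\le\psi$ there.

The operators $c_n=\psi_n(s_n)\in\mathcal A$ satisfy $c_ns_nc_n\le I$ and converge strongly to $\psi(Q_1)=I$. Take $\delta_n=1/(n+2)$ and
$$A_n=\delta_nI+(1-2\delta_n)c_na_n^2c_n,\qquad V_n=(1-2\delta_n)^{1/2}c_nb_n.\qquad∎$$

The next proposition is the main step.

**Proposition 7.** *Let $A,V\in\mathcal A$ satisfy $\delta I\le A\le A+VV^*\le(1-\delta)I$ with $\delta>0$. For every $\eta>0$ there is a random pair $(X,Y)$ with invariant law such that:*

- *$X\sim\mathbf P^A$;*
- *for every finite $F$, the law of $Y\cap F$ is within $\eta|F|$ of $\mathbf P^{(A+VV^*)_F}$ in total variation;*
- *$\mathbf P(y\in X\setminus Y)\le\eta$ for every $y\in E$.*

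*Proof.* **Step 1: local increments.** Join distinct sites $x,y$ if one of $A(x,y)$, $V(x,y)$, $V(y,x)$ is nonzero. This graph is $\Gamma$-invariant and has bounded degree. Let $\rho$ be its distance, $B_x$ the closed ball of radius one about $x$, and $\beta$ a bound for all $|B_x|$.

The operator $D_x=VI_{\{x\}}V^*$ is positive and supported on $B_x\times B_x$, and $\sum_xD_x=VV^*$ strongly. Put $\varepsilon=\eta/(2\beta)$ and take $R$ from Lemma 4. Choose an integer $N\ge\beta^{R+2}/\varepsilon$.

**Step 2: a random interpolation.** Let $u=(u_x)$ be i.i.d. uniform labels in $(0,1]$, and give $x$ the colour $\lceil Nu_x\rceil$. For $1\le j\le N$, let $S_j$ consist of the sites of colour $j$ having no other site of that colour within distance $R+2$. A ball of this radius has at most $\beta^{R+2}$ sites, so
$$\mathbf P\Big(x\notin\bigcup_jS_j\Big)\le\varepsilon.\tag{2}$$
For $0\le j\le N$, define
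$$Q^{(j)}=A+\sum_{x\in S_1\cup\dots\cup S_j}D_x.$$
Each $Q^{(j)}$ lies between $A$ and $A+VV^*$, and its entries vanish at distances greater than two. Lemmas 3 and 4 therefore apply to all these kernels with the same constants.

**Step 3: one extension.** Fix $j\ge1$ and condition on $u$. The blocks $B_x$, $x\in S_j$, are at mutual distance greater than $R$. Order them by their labels $u_x$, and let $C$ be the complement of their union.

The kernels $Q^{(j-1)}$ and $Q^{(j)}$ have the same compression to $C$. For $\xi\subseteq C$ and $x\in S_j$, let $\pi_x^\xi$ and $\widehat\pi_x^\xi$ be the determinantal measures with kernels
$$K_{B_x}^{Q^{(j-1)}}(C,\xi)\quad\text{and}\quad K_{B_x}^{Q^{(j)}}(C,\xi).$$
By (1), the second kernel is the first plus $D_x$. By (D2), $\pi_x^\xi\preceq\widehat\pi_x^\xi$.

We construct three couplings, each conditionally on $u$.

(a) Sample $X^{j-1}\sim\mathbf P^{Q^{(j-1)}}$. Apply Lemma 5 with target laws $\pi_x^{X^{j-1}\cap C}$ to obtain $Z$.

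(b) Sample $\xi\subseteq C$ from the common marginal on $C$, and set $Z\cap C=\widehat Z\cap C=\xi$. Independently for $x\in S_j$, sample $(Z\cap B_x,\widehat Z\cap B_x)$ from $\kappa(\pi_x^\xi,\widehat\pi_x^\xi)$. Then $Z\subseteq\widehat Z$.

(c) Sample $X^j\sim\mathbf P^{Q^{(j)}}$. Apply Lemma 5 with target laws $\widehat\pi_x^{X^j\cap C}$ to obtain $\widehat Z$.

In (a) and (c), the law $\nu_x$ of Lemma 5 differs from the target law only by additional conditioning on earlier blocks. These lie at distance greater than $R$ from $B_x$. Lemmas 4 and 5 give, for every $x\in S_j$,
$$\mathbf P(X^{j-1}\cap B_x\ne Z\cap B_x\mid u)\le\varepsilon,\qquad
\mathbf P(X^j\cap B_x\ne\widehat Z\cap B_x\mid u)\le\varepsilon.\tag{3}$$

**Step 4: invariance and gluing.** The sets $S_j$, their orders, the kernels $Q^{(j)}$, the conditional laws of Lemma 3, the replacement rule and $\kappa$ are all given by Borel rules that commute with $\Gamma$. Since the law of $u$ is invariant, the three laws of
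$$(u,X^{j-1},Z),\qquad(u,Z,\widehat Z),\qquad(u,\widehat Z,X^j)$$
are invariant.

By Lemma 5, the law of $(u,Z)$ is exactly the same in (a) and (b). Likewise, the law of $(u,\widehat Z)$ is the same in (b) and (c). Glue along these marginals, and then glue successive steps along $(u,X^j)$. This gives an invariant joint law for $u,X^0,\dots,X^N$ and all the auxiliary sets. Put $X=X^0$ and $Y=X^N$.

**Step 5: the estimates.** Since $Q^{(0)}=A$, we have $X\sim\mathbf P^A$. Also $Q^{(N)}_F=(A+VV^*)_F$ unless some $x$ with $B_x\cap F\ne\emptyset$ lies outside $\bigcup_jS_j$. By (2), this has probability at most $\beta|F|\varepsilon\le\eta|F|$.

Suppose that $y\in X\setminus Y$. Then $y\in X^{j-1}\setminus X^j$ for some $j$. Step $j$ changes nothing outside its blocks, so $y\in B_x$ for some $x\in S_j$. Since $Z\subseteq\widehat Z$, one of the two events in (3) occurs for this $x$.

At most $\beta$ sites $x$ satisfy $y\in B_x$, and each belongs to at most one $S_j$. The union bound is therefore independent of the number $N$ of steps:
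$$\mathbf P(y\in X\setminus Y\mid u)\le2\beta\varepsilon=\eta.\qquad∎$$

*Proof of Theorem A.* Apply Proposition 7 to the operators $A_n,V_n$ of Lemma 6 with $\eta=1/n$. Call the resulting law $\Lambda_n$. These laws are invariant, their marginals converge to $\mathbf P^{Q_0}$ and $\mathbf P^{Q_1}$, and $\Lambda_n(y\in X\setminus Y)\le1/n$ for every $y$. Every weak limit point is an invariant monotone coupling. ∎

## 4. Proofs of the corollaries

*Proof of Corollary 1.* Orient the edges arbitrarily, and use the orthonormal edge basis of the space of finite-energy antisymmetric edge functions. Network automorphisms act in this basis by signed permutation matrices.

By the transfer current theorem [BLPS, §7], $\mathsf{WSF}$ and $\mathsf{FSF}$ are determinantal. Their kernels are the projections onto $\bigstar$ and $\diamondsuit^\perp$, where $\bigstar$ and $\diamondsuit$ are the closed spans of the stars and of the finite cycles. Both spaces are invariant, and $\bigstar\subseteq\diamondsuit^\perp$. Theorem A gives the first assertion.

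For random networks we need a measurable choice of coupling. In Lemma 6, the polynomials, $\delta_n$ and the bounds on the number of nonzero entries depend only on $n$. We may thus choose $\beta,R,N$ depending only on $n$. Then $\Lambda_n(Q_0,Q_1)$ is defined by a single rule for all ordered pairs of kernels, and this rule is equivariant under all monomial unitaries. It is Borel, since the ingredients in Step 4 are Borel and the disintegrations used in gluing can be chosen jointly measurable in a parameter.

The two forests coincide on finite networks, so assume that the network is infinite. Enumerate and orient its edges measurably, and let $m$ be the law of the resulting pair of kernels. List the cylinder events of $2^E\times2^E$ as $\mathcal C_1,\mathcal C_2,\dots$. The vectors $(2^{-k}\Lambda_n(\mathcal C_k))_k$ form a bounded sequence in the Hilbert space $L^2(m;\ell^2)$. By weak compactness and Mazur's lemma, there are fixed finite convex combinations of $\{\Lambda_l:l\ge n\}$ that converge in norm. A subsequence of them converges $m$-almost everywhere.

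The set of pairs of kernels at which this subsequence converges on all cylinder events is Borel and invariant under all monomial unitaries. On it, the limit is a Borel equivariant choice of monotone coupling. The resulting random marking of the network does not depend on the root, enumeration or orientation. Averaging any mass transport over the marks shows that the marked network is unimodular. ∎

*Proof of Corollary 2.* First suppose that $\delta I\le Q,Q'\le(1-\delta)I$. Write $D=Q'-Q=D_+-D_-$, take $n\ge1/\delta$, and put $W_k=Q+kD/n$. For $0\le k<n$, the operator
$$W_k+D_+/n=W_{k+1}+D_-/n$$
is a kernel that commutes with $\Gamma$ and dominates both $W_k$ and $W_{k+1}$.

Theorem A gives $2n$ invariant monotone couplings, which we glue. In a monotone coupling, the disagreement probability at $x$ is the difference of the diagonal entries of the kernels. The total is therefore at most $(D_++D_-)(x,x)=|D|(x,x)$.

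In general, apply this to $\delta I+(1-2\delta)Q$ and $\delta I+(1-2\delta)Q'$, and take a weak limit as $\delta\to0$. ∎

## 5. Prediction entropy and the proof of Theorem B

For $x\notin C$, define the *prediction error*
$$\Delta_Q(x\mid C)=\inf_{f\in\ell^2(C)}\langle Q(e_x-f),e_x-f\rangle.$$
This is the Szegő infimum of [P, §1.1], with an arbitrary set $C$ as the past. It decreases as $C$ grows. If $Q_{C\cup\{x\}}$ is invertible, the Cauchy–Schwarz inequality and its equality case give
$$\Delta_Q(x\mid C)=\frac1{(Q_{C\cup\{x\}})^{-1}(x,x)}.\tag{4}$$
If $C$ is also finite, this equals $\det Q_{C\cup\{x\}}/\det Q_C$.

The following bound is known in essence from [LS, ST].

**Lemma 8.** *Almost surely, $\mathbf P^Q(x\in X\mid X\cap C)\ge\Delta_Q(x\mid C)$.*

*Proof.* We may assume $E=C\cup\{x\}$. Put $s=\Delta_Q(x\mid C)$. By the definition of $s$ and homogeneity, $Q^-=Q-sI_{\{x\}}$ is positive, hence a kernel. Let $\xi\subseteq C'\subseteq C$ with $C'$ finite. Expanding the determinant in (D1) in its $(x,x)$ entry gives
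$$\mathbf P^Q(X\cap C'=\xi,\ x\in X)-s\,\mathbf P^Q(X\cap C'=\xi)=\mathbf P^{Q^-}(X\cap C'=\xi,\ x\in X)\ge0.$$
Let $C'\uparrow C$ and use martingale convergence. ∎

### Proof of Theorem B(1)

Necessity follows by considering the events $\{F\subseteq X\}$.

For sufficiency, compactness reduces us to finite $E$. We may discard the sites with $p_x=0$. The hypothesis then makes $Q$ invertible. By Strassen's theorem, it suffices to fix an increasing event $\mathcal U$ and prove $\mathrm{Ber}(p)(\mathcal U)\le\mathbf P^Q(\mathcal U)$. We combine Edmonds's tight-set argument with a two-coordinate convexity argument of the kind used in pipage rounding.

Put $H(F)=-\log\det Q_F$, with $H(\emptyset)=0$. The increment
$$H(F\cup\{x\})-H(F)=-\log\Delta_Q(x\mid F)$$
increases with $F$. Hence
$$H(F\cup F')+H(F\cap F')\ge H(F)+H(F').\tag{5}$$

Call $a\in\mathbb R^E$ *admissible* if $a(F):=\sum_{x\in F}a_x\ge H(F)$ for all $F$, and call $F$ *tight* if equality holds. By (5), the tight sets of an admissible vector are closed under unions and intersections. Admissible vectors are nonnegative, and $(-\log p_x)_x$ is admissible by hypothesis. Define
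$$\Phi(a)=\mathrm{Ber}\big((e^{-a_x})_x\big)(\mathcal U).$$

Given an admissible vector, lower each coordinate in turn until it belongs to a tight set. This does not decrease $\Phi$, and at the end $E$ is tight. So it suffices to bound $\Phi$ on the compact set $\mathcal B$ of admissible vectors with $a(E)=H(E)$. Among the maximizers of $\Phi$ on $\mathcal B$, choose $a$ with $\sum_xa_x^2$ largest.

We claim that any two sites $x\ne y$ are separated by a tight set. Otherwise $a+t(e_x-e_y)\in\mathcal B$ for all small $|t|$. As a function of the occupation probabilities $r_x,r_y$ of these two sites, the product probability of $\mathcal U$ has the form
$$c_0+c_1r_x+c_2r_y+c_3r_xr_y.$$
Here $c_1,c_2\ge0$ because $\mathcal U$ is increasing. Along our line $r_xr_y$ is constant, so $\Phi$ is convex in $t$. Since it has a maximum at $t=0$, it is constant near $0$. Strict convexity of the sum of squares now contradicts the choice of $a$. This proves the claim.

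Take a maximal chain of tight sets from $\emptyset$ to $E$. Consecutive sets $F\subset F'$ differ by one site. Indeed, if a tight set $G$ separated two sites of $F'\setminus F$, then $F\cup(G\cap F')$ would refine the chain. We obtain an enumeration $x_1,x_2,\dots$ of $E$ with
$$e^{-a_{x_k}}=\Delta_Q(x_k\mid\{x_1,\dots,x_{k-1}\}).$$
Lemmas 8 and 5, with single-site blocks in this order, give $\mathrm{Ber}((e^{-a_x})_x)\preceq\mathbf P^Q$. Thus $\Phi(a)\le\mathbf P^Q(\mathcal U)$. ∎

### Proof of Theorem B(2)

We split each site into many copies, so that the prediction errors can be bounded independently of a random order. Let $\Gamma$ be the group of monomial unitaries commuting with $Q$.

Assume first that $Q\ge\delta I$ with $\delta>0$, and put $T=I-Q$. Write $[k]=\{1,\dots,k\}$, and let $\Pi_k$ be the $k\times k$ projection matrix with all entries $1/k$. For $n\ge2$, put $\theta=1-n^{-2}$ and
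$$\widetilde Q=\theta\,(I-T\otimes\Pi_n)\quad\text{on }\ell^2(E\times[n]).$$
This kernel commutes with the action of $\Gamma$ on the first coordinate. It lies between $\theta\delta I$ and $\theta I$, so Lemma 3 applies to it.

Let $\widetilde X\sim\mathbf P^{\widetilde Q}$ and $X=\{x:\{x\}\times[n]\subseteq\widetilde X\}$. Since $\Pi_n$ has rank one,
$$\det\widetilde Q_{F\times[n]}=\theta^{n|F|}\det Q_F.$$
Thus $X\sim\mathbf P^{\theta^nQ}$.

Take i.i.d. uniform labels $u_x$, independent of $\widetilde X$. Order the sites $(x,k)$ first by $k$ and then by $u_x$. The past of $(x,k)$ is contained in $(E\times[k])\setminus\{(x,k)\}$. With $t=k/n$, we have
$$\big(\widetilde Q_{E\times[k]}\big)^{-1}=\theta^{-1}\big(I-tT\otimes\Pi_k\big)^{-1}=\theta^{-1}\big(I+tT(I-tT)^{-1}\otimes\Pi_k\big).$$
Put $r_x(t)=\big(T(I-tT)^{-1}\big)(x,x)$. By (4) and Lemma 8, the conditional probability that $(x,k)\in\widetilde X$, given $u$ and the configuration on its past, is at least
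$$s_{x,k}=\frac{\theta}{1+r_x(k/n)/n}.$$

These numbers do not depend on $u$. Applying Lemma 5 conditionally on $u$ gives $\widetilde Z\subseteq\widetilde X$ with $\widetilde Z\sim\mathrm{Ber}((s_{x,k}))$. The joint law is invariant, as in Step 4 of Proposition 7.

Hence $Z=\{x:\{x\}\times[n]\subseteq\widetilde Z\}$ is invariantly coupled inside $X$, and has a product law with marginals $\prod_ks_{x,k}$. Since $r_x$ is continuous on $[0,1]$ and $\theta^n\to1$,
$$\prod_{k=1}^ns_{x,k}\longrightarrow\exp\Big(-\int_0^1r_x(t)\,dt\Big)=\exp\big((\log Q)(x,x)\big).$$
A weak limit as $n\to\infty$ proves the assertion for invertible $Q$.

For general $Q$, apply this to $\delta I+(1-\delta)Q$ and let $\delta\downarrow0$. The diagonal entries of the logarithms converge by monotone convergence, and another weak limit finishes the proof. ∎

## 6. Proof of Theorem C

The displayed relations follow from Theorem B. For amenable $\Gamma$, Li and Thom [LiT, Theorem 1.4] proved that every positive equivariant bounded operator satisfies
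$$\mathrm{FK}(Q)=\inf_{0<|F|<\infty}(\det Q_F)^{1/|F|}.$$
This gives equality throughout.

Now let $\Gamma$ be nonamenable. Choose a finite symmetric set $S\subseteq\Gamma\setminus\{o\}$ generating a nonamenable subgroup, and put $d=|S|$. The graph with edges $\{x,xs\}$, $s\in S$, is $d$-regular. There is $h>0$ such that every finite set $F$ has at least $h|F|$ boundary edges.

Let $J$ be the adjacency operator of this graph. For $0<\varepsilon\le1/4$, put
$$T=I+J/d,\qquad Q=I-\varepsilon T.$$
Since $0\le T\le2I$, the operator $Q$ is an equivariant kernel in the real group ring. Implicit constants below depend only on $d$.

**Arbitrary couplings.** For every nonempty finite $F$,
$$\operatorname{tr}T_F=|F|,\qquad\operatorname{tr}\big((T_F)^2\big)\le|F|\Big(1+\frac{d-h}{d^2}\Big).$$
Expanding the logarithm gives, uniformly in $F$,
$$-\frac{\log\det Q_F}{|F|}\le\varepsilon+\frac{\varepsilon^2}2\Big(1+\frac{d-h}{d^2}\Big)+O(\varepsilon^3).$$
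By Theorem B(1),
$$1-p_{\rm dom}(Q)\le\varepsilon+\frac{d-h}{2d^2}\,\varepsilon^2+O(\varepsilon^3).\tag{6}$$

**Invariant couplings.** Suppose $\mathbf P^Q$ invariantly dominates $\mathrm{Ber}(1-q)$. Taking complements gives an invariant coupling $X\subseteq Y$ with $X\sim\mathbf P^{\varepsilon T}$ and $Y\sim\mathrm{Ber}(q)$. In particular, $q\ge\varepsilon$.

For $s\in S$, the pair $\{o,s\}$ is contained in $Y$ with probability $q^2$, and in $X$ with probability $\varepsilon^2(1-d^{-2})$. Therefore
$$\frac{\varepsilon^2}{d^2}\le\mathbf P(o\in Y\setminus X,\ s\in Y)+\mathbf P(s\in Y\setminus X,\ o\in Y).$$
By invariance, the last term equals $\mathbf P(o\in Y\setminus X,\ s^{-1}\in Y)$.

Put $L=|Y\cap S|$. Summing over $s$ and using $L\le1+\binom L2$, we obtain
$$\frac{\varepsilon^2}{2d}\le\mathbf E\big[L\,\mathbf 1_{\{o\in Y\setminus X\}}\big]\le(q-\varepsilon)+\binom d2q^3.$$
Thus either $q>2\varepsilon$, or $q\ge\varepsilon+\varepsilon^2/(2d)-4d^2\varepsilon^3$. The second bound also holds in the first case, so
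$$1-p_{\rm inv}(Q)\ge\varepsilon+\frac{\varepsilon^2}{2d}-4d^2\varepsilon^3.\tag{7}$$

Combining (6) and (7) gives
$$p_{\rm dom}(Q)-p_{\rm inv}(Q)\ge\frac{h}{2d^2}\,\varepsilon^2-O(\varepsilon^3),$$
which is positive for small $\varepsilon$. ∎

The process in this example is 1-dependent and invariant under all automorphisms of the graph. Since $\mathrm{Ber}(p)=\mathbf P^{pI}$, it also shows that the hypothesis $Q_0\le Q_1$ in Theorem A cannot be weakened to $\mathbf P^{Q_0}\preceq\mathbf P^{Q_1}$.

## References

[A] T. Austin, *Entropy and determinants for unitary representations*, arXiv:2412.13751.

[AL] D. Aldous and R. Lyons, *Processes on unimodular random networks*, Electron. J. Probab. 12 (2007).

[B] L. Bowen, *Couplings of uniform spanning forests*, Proc. Amer. Math. Soc. 132 (2004).

[BBL] J. Borcea, P. Brändén and T. M. Liggett, *Negative dependence and the geometry of polynomials*, J. Amer. Math. Soc. 22 (2009).

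[BCLV] L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, *The Aldous–Lyons conjecture I: Subgroup tests*; L. Bowen, M. Chapman and T. Vidick, *The Aldous–Lyons conjecture II: Undecidability*, preprints.

[BLPS] I. Benjamini, R. Lyons, Y. Peres and O. Schramm, *Uniform spanning forests*, Ann. Probab. 29 (2001).

[L03] R. Lyons, *Determinantal probability measures*, Publ. Math. Inst. Hautes Études Sci. 98 (2003).

[L14] R. Lyons, *Determinantal probability: basic properties and conjectures*, Proc. ICM 2014; arXiv:1406.2707.

[LiT] H. Li and A. Thom, *Entropy, determinants, and $L^2$-torsion*, J. Amer. Math. Soc. 27 (2014).

[LP] R. Lyons and Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.

[LS] R. Lyons and J. E. Steif, *Stationary determinantal processes: phase multiplicity, Bernoullicity, entropy, and domination*, Duke Math. J. 120 (2003).

[LT] R. Lyons and A. Thom, *Invariant coupling of determinantal measures on sofic groups*, Ergodic Theory Dynam. Systems 36 (2016).

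[M] P. Mester, *Invariant monotone coupling need not exist*, Ann. Probab. 41 (2013).

[O] OpenAI, *The free uniform spanning forest is a factor of IID*, preprint, September 2026, github.com/openai/math.

[P] G. Popescu, *Entropy and multivariable interpolation*, Mem. Amer. Math. Soc. 184 (2006).

[RS] G. Ray and Y. Spinka, *Characterizations of amenability through stochastic domination and finitary codings*, arXiv:2304.13784.

[ST] T. Shirai and Y. Takahashi, *Random point fields associated with certain Fredholm determinants II: fermion shifts and their ergodic and Gibbs properties*, Ann. Probab. 31 (2003).
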